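\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Pentagram Invariants, Frequencies,\\ and Convex Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \medskip}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\sa{\mathsf a}
\def\sb{\mathsf b}
\def\dv{\operatorname{div}}

\begin{document}
\maketitle

\section{Introduction}

This paper answers three questions about the pentagram map:
\begin{enumerate}
\item Does it have any invariants besides the known ones?
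\item How does its motion change from one invariant torus to the next?
\item What is the closure of the orbit of a typical convex polygon?
\end{enumerate}
The answer to the second question leads to the other two.

\subsection{The Pentagram Invariants}

A {\it twisted $n$-gon\/} is a sequence of points $v_j$ in the projective
plane such that one projective transformation carries $v_j$ to $v_{j+n}$
for all $j\in\Z$. It is {\it closed\/} if $v_{j+n}=v_j$. We assume that any
$4$ consecutive vertices are in general position. Let $\cP_n$ and $\cC_n$ be
the spaces of twisted and closed $n$-gons over $\C$, modulo projective
equivalence. The {\it pentagram map\/} $T$ and the relabelling $\sigma$ are
\[
T(v)_j=(v_{j-1}v_{j+1})\cap(v_jv_{j+2}); \qquad \sigma(v)_j=v_{j+1}.
\]

Put $q=[n/2]$ and $m=[(n-1)/2]$. In [{\bf S2}], Schwartz gives coordinates
$x_1,y_1,\dots,x_n,y_n$ on $\cP_n$ and constructs the $2q+2$
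{\it pentagram invariants\/}
\[
O_1,\dots,O_q,O_n; \qquad E_1,\dots,E_q,E_n.
\]
We recall them in \S 2.1. He proves that these polynomials are
algebraically independent invariants of $\alpha=\sigma^{-1}T^2$. He then
makes three conjectures: the list is complete, its level sets are complex
tori, and the map translates these tori.

The last two conjectures are now theorems. Ovsienko, Schwartz and
Tabachnikov proved Liouville integrability on $\cP_n$ [{\bf OST1}] and on
$\cC_n$ [{\bf OST2}]. Soloviev [{\bf So}] identified the tori with Jacobians
in both cases. Weinreich [{\bf W}] completed and extended the twisted case to
all characteristics other than $2$. These results do not decide the first
conjecture, because an integrable map can have extra invariants. For
instance, $T$ is integrable on $\cC_5$ and $\cC_6$, but there it has finite
order [{\bf S1}]. We have not found a proof of the first conjecture in the
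literature. Here we prove it, along with its analogue for closed polygons.

Even $n$ calls for a small refinement. In this case let $X_i$ and $Y_i$ be
the products of the $x_j$ and of the $y_j$ over $j\equiv i$ mod $2$. Then
\[
O_q=(-1)^q(X_0+X_1),\quad O_n=X_0X_1,\quad
E_q=(-1)^q(Y_0+Y_1),\quad E_n=Y_0Y_1.
\]
The map $T$ swaps the $X_i$ and fixes the $Y_i$, while $\sigma$ swaps both
pairs. Define the list $I$ of {\it basic invariants\/} by
\[
I=\begin{cases}
(O_1,\dots,O_m,E_1,\dots,E_m,O_n,E_n) & n \text{ odd},\\
(O_1,\dots,O_m,E_1,\dots,E_m,X_0,X_1,Y_0,Y_1) & n \text{ even}.
\end{cases}
\]

\begin{theorem}\label{complete}
Let $k\ge1$.
\begin{enumerate}
\item For $n\ge3$, the polynomials on $\cP_n$ invariant under $T^{2k}$ form
the ring $\C[I]$, and the invariant rational functions form the field $\C(I)$.
\item For $n\ge7$, the rational functions on $\cC_n$ invariant under
$T^{2k}$ form the field generated by the restrictions of the basic invariants.
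\end{enumerate}
\end{theorem}

So Schwartz's lower bound $2[n/2]+2$ is the exact number of independent
invariants, for every iterate. Since $\alpha^n=T^{2n}$, the action of $T$
and $\sigma$ on $I$ gives the following.

\begin{corollary}
For $n\ge3$, the pentagram invariants generate the ring of polynomials
invariant under both $T$ and $\sigma$. For odd $n$ they generate the ring of
polynomials invariant under $\alpha$. For even $n$ that ring needs exactly
one more generator, $(X_0-X_1)(Y_0-Y_1)$, whose square is a polynomial in
the pentagram invariants.
\end{corollary}

\subsection{Frequencies}

We treat two cases at once. In the {\it twisted case\/} we set
$\cX=\cP_n$ and $g=2m$, with $n\ge3$. In the {\it closed case\/} we set
$\cX=\cC_n$ and $g=2m-3$, with $n\ge7$.

After a birational change of coordinates, the general level set of $I$ in
$\cX$ is a complex torus of dimension $g$, and $T^2$ translates it. For real
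polygons the general level set becomes a finite union of real $g$-tori. The
map $T^4$ acts on each of these by adding a {\it frequency vector\/}
$\rho\in\R^g/\Z^g$, which depends analytically on $I$. We show that $T$
satisfies the nondegeneracy condition of Kolmogorov.

\begin{theorem}\label{twist}
In both cases, the map $I\mapsto\rho$ has rank $g$ almost everywhere. In the
twisted case this remains true when only $O_1,\dots,O_m,E_1,\dots,E_m$ are
allowed to vary. Moreover:
\begin{enumerate}
\item For almost every real polygon and all $k\ge1$, the $T^{4k}$-orbit is
equidistributed in its real torus.
\item For almost every complex polygon and all $k\ge1$, the $T^{2k}$-orbit is
dense in its complex torus.
\item Periodic points of $T$ are dense in $\cX(\R)$ and in $\cX(\C)$.
\end{enumerate}
\end{theorem}

\subsection{Convex Polygons}

The pentagram map was first studied on the space $\cC_n^+\subset\cC_n(\R)$
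of convex $n$-gons, which it preserves. By [{\bf OST2}], almost every orbit
there lies on a finite union of $g$-tori. We determine its closure.

\begin{theorem}\label{convex}
Let $n\ge7$. For almost every $v\in\cC_n^+$ and all $k\ge1$, the forward
$T^{2k}$-orbit of $v$ is dense in the set of all convex $n$-gons having the
same basic invariants as $v$. Every measurable $T^{2k}$-invariant function on
$\cC_n^+$ agrees almost everywhere with a function of $I$.
\end{theorem}

For even $n$, the maps $T$ and $\sigma$ permute transitively the level sets
of $I$ inside one level set of the pentagram invariants. Thus, for every
$n\ge7$, the orbit of a typical unlabelled convex $n$-gon comes arbitrarily
close to every convex $n$-gon with the same $O$'s and $E$'s.

The bound $n\ge7$ is sharp in all three theorems. The words ``almost every''
cannot be dropped, since periodic polygons are dense. We work only in
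characteristic $0$.

\subsection{Paper Overview}

\begin{tabular}{l}
{\bf \S 2: The Spectral Curves}\\
\S 2.1: Basic Definitions; \S 2.2: A Nodal Curve; \S 2.3: Marked Curves\\
{\bf \S 3: Polygons and Divisors}\\
\S 3.1: The Construction; \S 3.2: The Map as a Translation\\
{\bf \S 4: The Twist Lemma}\\
\S 4.1: Infinite Order; \S 4.2: Monodromy; \S 4.3: The Rank Calculation\\
{\bf \S 5: Proofs of Theorems \ref{twist} and \ref{complete}}\\
{\bf \S 6: Proof of Theorem \ref{convex}}
\end{tabular}

\subsection{Sources of the Methods}

The linearization in \S 3 is due to Soloviev and Weinreich, and the method
goes back to van Moerbeke and Mumford [{\bf MM}]. We include a proof because
we need it for closed polygons, over $\R$, and for singular curves. George and
Inchiostro [{\bf GI}] proved that the translations of dimer systems have
infinite order in a setting that includes the twisted case of Lemma
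\ref{order}.

The plan of \S 4 follows the work of Andr\'e, Corvaja and Zannier
[{\bf ACZ}] on Betti maps. Lemma \ref{translations} is a case of a theorem of
Andr\'e [{\bf A}], and Lemma \ref{irred} adapts an idea of Ciliberto and van
der Geer [{\bf CG}]. The description of real tori that miss the theta divisor,
which underlies \S 6, is classical; see [{\bf DN}] and [{\bf V}].

\section{The Spectral Curves}

\subsection{Basic Definitions}

A twisted $n$-gon has a lift to vectors $V_j\in\C^3$ such that
\begin{equation}\label{rec}
V_{j+1}=V_j-x_jV_{j-1}+x_{j-1}y_{j-1}x_jV_{j-2}.
\end{equation}
The numbers $x_j,y_j$ are $n$-periodic, and they identify $\cP_n$ with
$(\C^*)^{2n}$. They are the variables $x_{2j-1},x_{2j}$ of [{\bf S2}, \S 3.2].
The subvariety $\cC_n$ is smooth and irreducible, of dimension $2n-8$.

Write $e_j=x_jy_j$. The $j$th vertex of $T^{-1}(v)$ is
$(v_{j-2}v_{j-1})\cap(v_jv_{j+1})$, which lifts to $V_{j+1}-V_j$. Substituting
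in Equation \ref{rec}, or using [{\bf S2}, Equation 7], we find that $T^{-1}$
is given by
\begin{equation}\label{map}
\tilde x_j=x_{j-1}\frac{1-e_{j-2}}{1-e_j};\qquad
\tilde y_j=y_j\frac{1-e_{j+1}}{1-e_{j-1}}.
\end{equation}

Give the block $\{j-1,j\}\subset\Z/n$ the weight $-x_j$, and the block
$\{j-2,j-1,j\}$ the weight $x_{j-1}y_{j-1}x_j$. For $k\le q$, the polynomial
$O_k$ is the sum, over all sets of $k$ disjoint blocks, of the product of the
weights. The polynomial $E_k$ is defined in the same way from $-y_j$ and
$y_{j-1}x_jy_j$. Finally $O_0=E_0=1$, $O_n=\prod x_j$ and $E_n=\prod y_j$.

Replacing $(x_j,y_j)$ by $(zx_j,y_j/z)$ turns Equation \ref{rec} into
\begin{equation}\label{recz}
\psi_{j+1}-\psi_j=-x_jz\,(\psi_{j-1}-e_{j-1}\psi_{j-2}).
\end{equation}
Let $M(z)$ be the shift by $n$, acting on the solutions. Expanding the traces
of $M$ and $M^{-1}$ gives Schwartz's monodromy formula in the form
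\begin{equation}\label{spec}
\det(w-M(z))=w^3-w^2\sum_{k=0}^qO_kz^k+wO_n\sum_{k=0}^qE_kz^{n-k}-O_n^2E_nz^n.
\end{equation}
We call this the {\it spectral polynomial\/} of the polygon.

Its Newton polygon is the parallelogram $\Pi$ whose corners are the monomials
$w^3,w^2,wz^n,z^n$. This has area $n$. It has $2q+4$ lattice points, of which
$2m$ are interior. A polynomial supported in $\Pi$ is {\it full\/} if its $4$
corner coefficients are nonzero. It is {\it normal\/} if also the coefficients
of $w^3$ and $w^2$ are $1$ and $-1$. A full polynomial $F$ is made normal by a
unique rescaling of $F$ and $w$. Each normal polynomial has the form of
Equation \ref{spec} for unique values of the $O$'s and $E$'s.

We now define a surface $W$ and vector spaces $\cL_0\subset\cL$.
\begin{itemize}
\item In the twisted case, $W$ is the toric surface of $\Pi$. The space $\cL$
consists of all polynomials supported in $\Pi$, and $\cL_0$ is spanned by the
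interior monomials. Put $d=2n$.
\item In the closed case, $W$ is the blow-up of the toric surface at
$(z,w)=(1,1)$. The space $\cL=\cL_0$ consists of the polynomials supported in
$\Pi$ that vanish to order $3$ at this point. Put $d=2n-9$.
\end{itemize}
The elements of $\cL$ are sections of a line bundle on $W$ with
self-intersection $d$. A full $F\in\cL$ defines a curve $C_F$ in the smooth
part of $W$, of arithmetic genus $g$. In the closed case $C_F$ is the strict
transform; the multiplicity at $(1,1)$ is exactly $3$ because
$F(1,w)\not\equiv0$. A triple point imposes at most $6$ conditions, and
$q+m=n-1$. So, in both cases,
\begin{equation}\label{dimL}
\dim\cL\ge d-g+2.
\end{equation}
In the closed case we will use the following elements of $\cL$:
\begin{equation}\label{Gs}
G_1=w^2(z-1)^3;\quad G_2=wz^{n-q}(z-1)^3;\quad G_3=w(z-1)^2(z^{n-q}-w).
\end{equation}

\subsection{A Nodal Curve}

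\begin{lemma}[Nodal Lemma]\label{nodal}
There is a full $F_0\in\cL$ whose curve is irreducible and rational, with $g$
nodes and no other singularities. Evaluation at the nodes maps $\cL_0$ onto
$\C^g$. Also, equality holds in Equation \ref{dimL}.
\end{lemma}

\startproof
Take $a=4$ in the twisted case and $a=1+2\cos(2\pi/n)$ in the closed case. Let
$F_0=\prod_{i=1}^3(w-t_i^n)$, where the $t_i$ are the roots of
\begin{equation}\label{cubic}
t^3-at^2+azt-z=0.
\end{equation}
Up to rescaling, this is the spectral polynomial of the polygon
$x_j=y_j=1/a$. So it is full. Its curve is parametrized by
\[
z(t)=\frac{t^2(a-t)}{at-1};\qquad w(t)=t^n.
\]
The only zero of $z$ in $\C^*$ is $a$, so no nontrivial rotation of $t$
preserves $z$. Hence the parametrization is birational and $F_0$ is irreducible.

Let $1\le k\le m$ and $\kappa=2\cos(\pi k/n)$. If $a-\kappa>1$, the equation
\[
(a-\kappa s)(a-\kappa/s)=1,\quad\text{that is,}\quad
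s+\frac1s=2+\frac{(a-\kappa)^2-1}{a\kappa},
\]
has two positive roots $s\ne1$. For either root, the three numbers
$se^{\pi ik/n}$, $se^{-\pi ik/n}$ and $a-\kappa s$ have sum $a$, and so do their
reciprocals. They are therefore the roots of Equation \ref{cubic} for some
$z\ne0$. The first two have the same $n$th power, so they give a point of the
curve with at least two branches. The third is real, so $z$ determines $k$ and
$s$. In the twisted case every $k$ qualifies, and we get $2m=g$ such points.

In the closed case the values $k\ge3$ qualify, and we get $2m-4$ points. At
$z=1$ the roots of Equation \ref{cubic} are $1$ and $e^{\pm2\pi i/n}$. Thus
$(1,1)$ is a further point, with three branches, and $F_0\in\cL$. Since
$z(1/t)=1/z(t)$, the function $tz'(t)/z(t)$ is invariant under $t\to1/t$. So the
branches at $t=e^{\pm2\pi i/n}$ are tangent, and they still meet after the
blow-up. Again we have $g$ points with at least two branches.

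The arithmetic genus is $g$, so these points are nodes and there are no other
singularities.

An element of $\cL$ that vanishes at the nodes pulls back to a section of
$\mathcal O(d)$ on the $t$-line with $2g$ prescribed zeros. Such sections form a
space of dimension $d-2g+1\ge0$. Only multiples of $F_0$ pull back to $0$. So
the evaluation map $\cL\to\C^g$ has kernel of dimension at most $d-2g+2$. It
follows that the map is onto and that Equation \ref{dimL} is an equality.

It remains to treat $\cL_0$ in the twisted case. Its elements vanish on the
toric boundary, which meets the curve $2+2\gcd(n,2)$ times. One that also
vanishes at the nodes has $2n+2>d$ zeros on the $t$-line. It is then a multiple
of $F_0$, hence $0$. Since $\dim\cL_0=g$, we are done.
\endproof

Near the $i$th node the family of curves has the form $uu'=\epsilon_i(F)$. The
differential of $\epsilon_i$ at $F_0$ is a nonzero multiple of evaluation at
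that node. Hence
\begin{equation}\label{smoothing}
d\epsilon_1,\dots,d\epsilon_g\text{ are linearly independent on }\cL_0.
\end{equation}

Let $S\subset\cL$ be the Zariski open set of full $F$ for which $C_F$ is smooth
and transverse to the toric boundary. It is nonempty. Smoothness is generic by
Equation \ref{smoothing}. Transversality is automatic for odd $n$. For even $n$
it says that the quadratics on the two long edges of $\Pi$ have distinct roots.
This is generic because their middle coefficients can be varied with the corners
fixed; in the closed case, add multiples of $z^{q-3}G_1$ and $G_2$. For $F\in S$
the curve $C_F$ is connected and has genus $g$.

\subsection{Marked Curves}

Let $F$ be an irreducible normal polynomial, and let $C$ be the smooth
projective model of $\{F=0\}$. The edges of $\Pi$ give {\it marked points\/}
$P,P',Q_j,Q'_j$ on $C$, with $j$ taken mod $2$, such that $w(P)=1$ and
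\begin{equation}\label{divs}
\dv z=P+Q_0+Q_1-P'-Q_0'-Q_1';\qquad \dv w=\sum_{j=1}^n(Q_j-Q_j').
\end{equation}
For odd $n$ we have $Q_0=Q_1$ and $Q_0'=Q_1'$. For even $n$ we must choose the
order in each pair, and we call this choice a {\it marking\/}. The values of
$w/z^q$ on the two pairs are the roots of the two edge quadratics. So, when
$F\in S$, these values distinguish the $4$ markings.

Let $B$ be the variety of marked normal polynomials obtained by rescaling
elements of $S$. In the twisted case this divides $S$ by $(\C^*)^2$. In the
closed case it only divides by $\C^*$, because the rescaled triple point has
$w=\frac13\sum_{k=0}^q O_k$ and this recovers the scale of $w$. By the Nodal
Lemma, every component of $B$ has dimension $\dim\cX-g$. Let $\cJ\to B$ be the
family whose fiber is ${\rm Pic}^g(C)$.

\section{Polygons and Divisors}

\subsection{The Construction}

Let $F$ be any irreducible normal polynomial with a marking. Let $D$ be a general
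effective divisor on $C$ whose degree is the genus of $C$. Define
\[
D_0=D;\qquad D_{j+1}=D_j+Q_j'-Q_j.
\]
Equation \ref{divs} gives
\begin{equation}\label{shifts}
D_{j+n}=D_j-\dv w;\qquad D_{j+2}=D_j-\dv z+P-P'.
\end{equation}
Write $L(\Xi)$ for the space of functions $f$ with $\dv f+\Xi\ge0$. Every divisor
$\Xi$ below is $D$ plus a fixed divisor, and only finitely many classes occur.
Since $D$ is general, $\dim L(\Xi)=\deg\Xi-\deg D+1$ whenever
$\deg\Xi\ge\deg D-1$.

In particular $L(D_j)$ is a line. Its generator $\psi_j$ has exactly the order
allowed by $D_j$ at each marked point. Normalize so that $\psi_j(P)=1$. Then
$\psi_{j+n}=w\psi_j$. The ratio $\psi_{j+1}/\psi_j$ has a pole at $Q_j'$ and a
zero at $Q_j$.

\begin{lemma}\label{construct}
The $\psi_j$ satisfy Equation \ref{recz} for a unique polygon
$\Phi(F,D)\in\cP_n$. Its spectral polynomial is $F$. For even $n$,
\begin{equation}\label{marks}
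\frac{w}{z^q}(Q_i')=(-1)^qX_i;\qquad \frac{w}{z^q}(Q_i)=(-1)^qO_nY_{i+1}.
\end{equation}
\end{lemma}

\startproof
Put $e_j=(\psi_j/\psi_{j-1})(P')\ne0$. The function $\psi_{j+1}-\psi_j$ is a
nonzero element of the line $L(D_j+Q_j'-P)$. The function
$\psi_{j-1}-e_{j-1}\psi_{j-2}$ is a nonzero element of $L(D_{j-2}+Q_j'-P')$. By
Equation \ref{shifts}, multiplication by $z$ takes the second line to the first.
This gives Equation \ref{recz} with $x_j\ne0$, and we put $y_j=e_j/x_j$. The pole
of $z$ at $P'$ shows that no other choice of $e_j$ works. So the coefficients
are unique and $n$-periodic.

The sequence $\psi$ is an eigenvector of $M(z)$ with eigenvalue $w$. Thus
$\det(w-M(z))$ vanishes on $C$. Both this polynomial and $F$ are monic cubics in
$w$, and $F$ is irreducible. So they agree.

The leading terms of Equation \ref{recz} give
\[
\frac{\psi_{j+1}}{z\psi_{j-1}}(Q_j')=-x_j;\qquad
\frac{\psi_j}{z\psi_{j-2}}(Q_j)=-x_jx_{j-1}y_{j-1}.
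\]
Multiplying over $j\equiv i$ mod $2$ gives Equation \ref{marks}.
\endproof

Replacing $D$ by an equivalent divisor multiplies all the $\psi_j$ by one
function. So the polygon depends only on the class of $D$.

\subsection{The Map as a Translation}

\begin{lemma}\label{linear}
The map $\Phi$ is a birational map from $\cJ$ to $\cX$, defined over $\R$. The
variety $B$ is irreducible, and $I$ generates its function field. On each fiber
of $\cJ$, the map $T^2$ is translation by the class of
\[
\xi=2P-Q_0'-Q_1'.
\]
\end{lemma}

\startproof
The construction is algebraic and commutes with complex conjugation. The
functions $\psi_{j+1},\psi_j,z\psi_{j-1}$ lie in the $3$-dimensional space
$L(D_j+Q_j'+P')$. Their poles at $Q_j'$ and $P'$ show that they form a basis.

Let $Z\subset C$ be the subscheme $z=1$, of length $3$. Let
$V_j\in\mathcal O_Z\cong\C^3$ be the restriction of $\psi_j$. These vectors satisfy
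Equation \ref{rec}. Any three consecutive ones are independent, because
$L(D_j+Q_j'+P'-Z)=0$. So they represent the vertices of $\Phi(F,D)$.

In the closed case, let $(1,\lambda)$ be the triple point of $F$. Then
$F/(z-1)^3$ is a monic cubic in $(w-\lambda)/(z-1)$ with coefficients in
$\C[z]$. So this quotient is regular along $Z$, and $w=\lambda$ on $Z$. Hence
$V_{j+n}=\lambda V_j$, and the polygon is closed.

By Lemma \ref{construct}, the values of $I$ determine $F$ and the marking, and
conversely. The polygon also determines the eigenvector $\psi$ up to a scalar
function. It therefore determines the map
$[\psi_1:\psi_0:z\psi_{-1}]$ from $C$ to $\P^2$. This is the map given by the
complete system $|D+Q_0'+P'|$. A general class of degree $g+2$ has no base
points, so the map determines the class of $D$. Thus $\Phi$ is injective on a
dense open set. Every component of $\cJ$ has the dimension of the irreducible
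variety $\cX$. So there is only one component, and $\Phi$ is birational.

The vertices of the inverse pentagram image are the restrictions to $Z$ of the
functions $\psi_{j+1}-\psi_j$. These span the lines $L(\tilde D_j)$, where
$\tilde D_j=D_j+Q_j'-P$. We have $\tilde D_{j+1}=\tilde D_j+Q'_{j+1}-Q_j$. So
$T^{-1}$ adds $Q_0'-P$ to $D$ and swaps the labels of $Q_0'$ and $Q_1'$. Doing
this twice subtracts $\xi$ and restores the marking.
\endproof

The divisor $\xi$ does not depend on the marking, so it is defined over all of $S$.

\section{The Twist Lemma}

\subsection{Infinite Order}

\begin{lemma}\label{order}
The map $T$ has infinite order on $\cX$. Hence no nonzero multiple of $\xi$ is
principal on every curve of $S$.
\end{lemma}

\startproof
For $a\ne0,\pm1$, the polygon $x_j=y_j=1/a$ is fixed by $T$ and $\sigma$. Let
$\zeta=e^{2\pi ik/n}$. Consider the plane of tangent vectors on which
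$d\log x_j$ and $d\log y_j$ are proportional to $\zeta^j$. By Equation \ref{map},
the derivative of $T^{-1}$ acts on this plane by
\[
\begin{pmatrix}\zeta^{-1}(1+c)&\zeta^{-1}c\\-c&1-c\end{pmatrix};
\qquad c=\frac{\zeta-\zeta^{-1}}{a^2-1}.
\]
Put $\kappa=2\cos(\pi k/n)$. The eigenvalues are $e^{-\pi ik/n}\mu^{\pm1}$, where
$\nu=\mu+\mu^{-1}$ satisfies
\[
\nu=\frac{\kappa(a^2+3-\kappa^2)}{a^2-1};\qquad
\nu^2-4=\frac{(\kappa^2-4)(a^2-(\kappa+1)^2)(a^2-(\kappa-1)^2)}{(a^2-1)^2}.
\]
Suppose that $T$ has finite order on $\cX$ and that the plane is tangent to $\cX$.
Then $\nu$ is an algebraic integer in $[-2,2]$. For real $a$ this rules out
\begin{equation}\label{hyp}
1\le\kappa<2,\qquad \kappa-1<|a|<\kappa+1.
\end{equation}
In the twisted case, $k=1$ and $a=3/2$ give a contradiction.

In the closed case take $a=1+2\cos\phi$ with $\phi=2\pi\ell/n$. The fixed point is
the closed star polygon with vertices $(\cos j\phi,\sin j\phi)$. The tangent space
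of $\cC_n$ there is $(\bigoplus_jT_{v_j}\P^2)/\mathfrak{sl}_3$. As a representation
of $\langle\sigma\rangle$, the direct sum is twice the regular representation. On
$\mathfrak{sl}_3$ the eigenvalues are $1,e^{\pm i\phi},e^{\pm2i\phi}$. So our plane
is tangent to $\cC_n$ whenever $k\not\equiv0,\pm\ell,\pm2\ell$ mod $n$. The
following choices meet this condition.
\begin{itemize}
\item For odd $n\ge7$, take $\ell=m$ and $k=2$. Then $|a|=2\cos(\pi/n)-1$, and
Equation \ref{hyp} holds.
\item For even $n\ge10$, take $\ell=m$ and $k=3$. Then $|a|=2\cos(2\pi/n)-1$, and
Equation \ref{hyp} holds.
\item For $n=8$, take $\ell=1$ and $k=3$. Then $\nu^2=1+1/\sqrt2$, which is not an
algebraic integer.
\end{itemize}
The last statement of the lemma now follows from Lemma \ref{linear}.
\endproof

\subsection{Monodromy}

In this chapter, monodromy refers to the family $\cY\to S$ of curves $C_F$. Fix a
fiber $C$ and put $H=H_1(C,\C)$. We use two theorems of Deligne
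[{\bf D}, 4.1.1 and 4.2.6]. Consider a smooth projective family over a smooth
connected variety. First, every monodromy-invariant cohomology class on a fiber
is the restriction of a class on any given smooth compactification of the total
space. Second, the monodromy representation on the cohomology of a fiber is
semisimple.

\begin{lemma}\label{irred}
The monodromy representation on $H$ is irreducible. Also, $\cY$ is a rational variety.
\end{lemma}

\startproof
There is a dense Zariski open $U\subset(\C^*)^2$ on which $\cL$ has no base points
and separates points. In the twisted case this is clear from $w^3,w^2,zw^2$. In
the closed case it follows from Equation \ref{Gs}, since
\[
G_1/G_2=w/z^{n-q};\qquad (G_2-G_1)/G_3=z-1.
\]
The pairs $(F,p)\in\cL\times U$ with $F(p)=0$ form a vector bundle over $U$. So
$\cY$ is rational.

Let $\cZ=\cY\times_S\cY$. Let $\cZ'\subset\cZ$ consist of the triples $(F,p,p')$
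with $p,p'\in U$ and $p\ne p'$. Two such points impose independent conditions on
$F$. So $\cZ'$ is open in a vector bundle over an open subset of $\C^4$. In
particular it is rational and has trivial Picard group. Let $\overline\cZ$ be a
smooth projective compactification of $\cZ$. Being rational, it has $h^{2,0}=0$,
so $H^2(\overline\cZ)$ is spanned by divisor classes. Hence it is spanned by the
divisorial components of $\overline\cZ-\cZ'$.

On a general fiber $C\times C$, these components are supported on the diagonal and
on finitely many curves $\{p\}\times C$ and $C\times\{p\}$. By Deligne's first
theorem, the invariant part of $H^1(C)\otimes H^1(C)$ is spanned by the K\"unneth
component of the diagonal. In other words, only scalars commute with the
monodromy on $H$. Semisimplicity finishes the proof.
\endproof

Let $N=\{P,Q_0',Q_1'\}$. Let $\cA$ be the set of $\gamma\in H_1(C,N;\C)$ with
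$\partial\gamma=2\xi$. This is an affine space over $H$, and the monodromy acts on
it. Let $\Gamma$ be the Zariski closure of the monodromy group in the affine group
of $\cA$.

\begin{lemma}\label{translations}
The group $\Gamma$ contains every translation of $\cA$.
\end{lemma}

\startproof
The translations in $\Gamma$ form an invariant subspace of $H$. By Lemma
\ref{irred}, it is enough to show that this subspace is nonzero. Suppose it is
zero. Then $\Gamma$ acts faithfully and irreducibly on $H$, so it is reductive. It
therefore fixes a point of $\cA$. The monodromy is defined over $\Q$, so we may take
this point to be rational. By duality we get an invariant class in $H^1(C-N,\Q)$
whose residue divisor is a nonzero multiple of $\xi$.

Let $\cY^\circ\to S$ be the fiber bundle with fibers $C_F-N$. It has the section
$P'$, so $H^2(S)\to H^2(\cY^\circ)$ is injective. The Leray sequence then shows
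that our class extends to $H^1(\cY^\circ,\Q)$. A smooth projective
compactification of $\cY^\circ$ is rational, so it has $H^1=0$. It follows that
every class in $H^1(\cY^\circ,\Q)$ is a rational multiple of $d\log f/2\pi i$, for
a nowhere vanishing regular function $f$ on $\cY^\circ$. On each fiber, the divisor
of our $f$ is the same nonzero multiple of $\xi$. This contradicts Lemma \ref{order}.
\endproof

\subsection{The Rank Calculation}

Work over a small ball in $S$. Choose any symplectic basis $\sa_i,\sb_i$ of
$H_1(C,\Z)$ and any $\gamma\in\cA$, and transport them over the ball. Let
$\omega_1,\dots,\omega_g$ be the holomorphic differentials dual to the $\sa_i$. Put
\begin{equation}\label{rho}
\tau_{ij}=\int_{\sb_j}\omega_i;\qquad \rho_i=\int_\gamma\omega_i.
\end{equation}
Say that a holomorphic map from the ball to $\C^g$ is {\it degenerate\/} if its
differential, restricted to $\cL_0$, has rank less than $g$ everywhere. This
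property persists under analytic continuation.

\begin{lemma}\label{KS}
For some $\mu\in\C^g$, the map $\tau\mu$ is not degenerate.
\end{lemma}

\startproof
Under a change of symplectic basis, $d\tau$ becomes $K^t\,d\tau\,K$ for an
invertible matrix function $K$. So the existence of a point and a vector $\mu$ for
which $(d\tau)\mu$ has rank $g$ on $\cL_0$ does not depend on the basis. Since $S$
is connected, it does not depend on the ball either.

We may therefore work near $F_0$ and take the $\sa_i$ to be the vanishing cycles of
the nodes. The standard degeneration formula for periods [{\bf F}, Chapter III]
says that
\[
\tau=\frac1{2\pi i}\,{\rm diag}(\log\epsilon_1,\dots,\log\epsilon_g)+\tau_0,
\]
with $\tau_0$ holomorphic at $F_0$. (Apply it to one node at a time, and extend
$\tau_0$ across codimension $2$.) By Equation \ref{smoothing}, there are vector
fields $\partial_k$ near $F_0$, tangent to $\cL_0$, with
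$\partial_k\epsilon_i=\delta_{ik}$. For $\mu=(1,\dots,1)$, the matrix with entries
$2\pi i\,\epsilon_k\partial_k(\tau\mu)_j$ tends to the identity as $F\to F_0$.
\endproof

\begin{lemma}[Twist Lemma]
For all the choices above, $\rho$ is not degenerate.
\end{lemma}

\startproof
Suppose that it is. For $h\in\Gamma$, define a matrix and a vector by
\[
(\Omega_h)_{ij}=\int_{h\sa_j}\omega_i;\qquad (p_h)_i=\int_{h\gamma}\omega_i.
\]
At each point of the ball, the linear map $(\det\Omega_h)^2\,d(\Omega_h^{-1}p_h)$
depends polynomially on $h$. If $h$ is the monodromy of a loop, then
$\Omega_h^{-1}p_h$ is the continuation of $\rho$ along the loop. In that case the
linear map has rank less than $g$ on $\cL_0$. By Zariski density, the same holds
for all $h\in\Gamma$.

By Lemma \ref{translations}, we may take $h$ to be translation by
$s\sum\mu_j\sb_j$, for any $s\in\C$ and $\mu\in\C^g$. Then $\Omega_h$ is the
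identity and $p_h=\rho+s\tau\mu$. Dividing by $s$ and letting $s\to\infty$, we see
that $\tau\mu$ is degenerate for all $\mu$. This contradicts Lemma \ref{KS}.
\endproof

Rescaling does not change the marked curve. So the Twist Lemma says that $\rho$ has
generic rank $g$ on $B$. In the twisted case, the directions in $\cL_0$ are exactly
those in which only $O_1,\dots,O_m,E_1,\dots,E_m$ vary.

\section{Proofs of Theorems \ref{twist} and \ref{complete}}

\subsection{Proof of Theorem \ref{twist}}

A point $b\in B(\R)$ gives a real curve $C$ on which the marked points are real. Call
the components of $C(\R)$ {\it ovals\/}. We recall some facts about curves with real
points [{\bf GH}, \S\S 2--4]. There are at most $g+1$ ovals. Each real divisor class
contains a conjugation-invariant divisor. The real classes of a given degree form
finitely many real $g$-tori. Two of them lie in the same torus exactly when their
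degrees on each oval have the same parity.

It follows that $2\xi$ lies in the identity component of the real Jacobian. So $T^4$
preserves each real torus.

Conjugation reverses the intersection form. Hence the cycles it fixes form a primitive
Lagrangian sublattice of $H_1(C,\Z)$. Choose $\sa_1,\dots,\sa_g$ to be a basis of this
sublattice. The integrals of the $\omega_i$ then identify the identity component with
$\R^g/\Z^g$. So we can choose an integral chain $\gamma\in\cA$ for which the vector
$\rho$ of Equation \ref{rho} is real. At nearby real points,
${\rm Im}\,\rho\in({\rm Im}\,\tau)\Z^g$, and so $\rho$ stays real by continuity. This
$\rho$ is the frequency vector.

A nonzero holomorphic function on a ball around $b$ is nonzero almost everywhere on
the real points of the ball. So the Twist Lemma gives the rank statements.

Therefore $1,\rho_1,\dots,\rho_g$ are independent over $\Q$ for almost all
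$b\in B(\R)$. Weyl's equidistribution theorem gives Item 1. Here we discard the null
set of polygons whose orbits leave the open set where Lemma \ref{linear} gives an
honest conjugacy.

For Item 2, write $\rho=\beta'+\tau\beta''$ with $\beta',\beta''\in\R^g$. These are
real analytic functions on the universal cover of $B(\C)$. They are the coordinates of
$2\xi$ in the Jacobian, viewed as $\R^{2g}/\Z^{2g}$. The set $B(\R)$ is nonempty,
because real polygons are Zariski dense in $\cX$. Take a real point as above at which
$d\rho$ has rank $g$. There $\beta''=0$, so $d\rho=d\beta'+\tau\,d\beta''$. Hence
$(\beta',\beta'')$ is a submersion at that point. By analyticity it is a submersion
almost everywhere. Item 2 now follows like Item 1.

Finally, these two submersions take rational values on dense subsets of $B(\R)$ and
$B(\C)$. Over such a point $\xi$ is torsion. If the fiber meets the open set of
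conjugacy, a dense set of its points have their whole finite orbit in that set. This
proves Item 3.

\subsection{Proof of Theorem \ref{complete}}

Let $f$ be a rational function on $\cX$ invariant under $T^{2k}$. By Item 2 of Theorem
\ref{twist}, $f\circ\Phi$ is constant on almost every fiber of $\cJ\to B$. So its
derivative along the fibers vanishes identically. The fibers are connected, and hence
$f\in\C(B)=\C(I)$. This proves both statements about rational functions.

For polynomials, regard $I$ as a polynomial map $\C^{2n}\to\C^{2q+2}$.

\begin{lemma}\label{onto}
Every irreducible hypersurface in $\C^{2q+2}$ meets the image of $I$ in a Zariski
dense subset of the hypersurface.
\end{lemma}

\startproof
Suppose first that $O_nE_n$ does not vanish identically on the hypersurface. A general
point of it defines a normal polynomial $F$ by Equation \ref{spec}. If $F$ is
irreducible, choose the marking that fits Equation \ref{marks}. Then Lemma
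\ref{construct} gives a preimage. So it suffices to see that the reducible $F$ have
codimension at least $2$.

A reducible $F$ is a monic cubic in $w$ whose constant term is a monomial. So it has a
root $w=cz^i$, and the shape of $\Pi$ forces $i=0$ or $i=n/2$. If $i=0$, the
coefficients of $z$ and $z^{n-1}$ in $F(z,c)$ give $O_1=E_1=0$. If $i=n/2$, the
coefficients of $z^{3q}$, $z^{2q}$ and $z^{2q+1}$ in $F(z,cz^q)$ give
\[
(-1)^qc=X_j=O_nY_{j'}\ \text{ for some }j,j';\qquad cO_1=O_nE_{q-1}.
\]
In both cases we have two independent conditions.

The remaining hypersurfaces are coordinate hyperplanes. Consider $O_n=0$ for odd $n$,
or $X_0=0$ for even $n$. Let $K\subset\C^{2n}$ be the subspace where $x_j=y_j=0$ unless
$j\in\{1,3,\dots,2q-1\}$. On $K$, the functions $O_1,\dots,O_q$ are, up to sign, the
elementary symmetric functions of the $q$ remaining $x$'s. The same goes for the $E$'s
and the $y$'s. Thus $I(K)$ is the whole subspace $O_n=E_n=0$, or $X_0=Y_0=0$. This has
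codimension $2$.

The closure of $I(\{x_n=0\})$ is irreducible and lies in our hyperplane. It contains
$I(K)$ strictly, since $E_n\not\equiv0$ on $\{x_n=0\}$. So it is the hyperplane. The
other hyperplanes are treated by using $y_n$ in place of $x_n$, and by applying $\sigma$.
\endproof

Now let $f$ be an invariant polynomial. We know that $f=f_1(I)/f_2(I)$ with $f_1,f_2$
coprime polynomials. Then $f_1$ vanishes at every point of the image of $I$ where $f_2$
does. By Lemma \ref{onto}, every irreducible factor of $f_2$ divides $f_1$. So $f_2$ is
constant, and Theorem \ref{complete} is proved.

\section{Proof of Theorem \ref{convex}}

We are in the closed case. We know that typical orbits fill their real tori. What
remains is to show that only one torus in each level set carries convex polygons.

\subsection{The Convex Torus}

\begin{lemma}\label{torus}
Let $b\in B(\R)$, and let $\T$ be one of the real tori in ${\rm Pic}^g(C)$. Suppose that
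$|e_0\circ\Phi|$ is defined and bounded below by a positive constant on a dense subset of
$\T$. Then $C$ has $g+1$ ovals, and $\T$ consists of the real classes $D$ for which $D-P'$
has odd degree on every oval.
\end{lemma}

\startproof
For $D\in\T$, let $r$ be the number of ovals on which $D-P'$ has odd degree. Then
$r\equiv g-1$ mod $2$ and $r\le g+1$. We must rule out $r\le g-1$.

Suppose that $r\le g-1$. Consider the effective divisors made of one point on each of
these $r$ ovals and $(g-1-r)/2$ pairs of non-real conjugate points. Their classes lie in
$\T-P'$. They fill an open set of real points of the symmetric power ${\rm Sym}^{g-1}C$.
So their classes are Zariski dense in the theta divisor
$\Theta\subset{\rm Pic}^{g-1}(C)$ of effective classes.

The divisor $\Theta$ is irreducible, and no nonzero translation preserves it. The classes
$P'-P$ and $Q_{-1}-Q'_{-1}$ are nonzero because $g\ge1$. So there is a class $D^*\in\T$ with
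\[
D^*-P'\in\Theta;\qquad D^*-P\notin\Theta;\qquad D^*_{-1}-P'\notin\Theta.
\]
For $D$ near $D^*$, the last two conditions say that $\mathcal O(D)$ and
$\mathcal O(D_{-1})$ each have a single section up to scale. Call these sections $\psi_0$
and $\psi_{-1}$. They can be chosen continuously in $D$, and $\psi_0(P)$ and
$\psi_{-1}(P')$ are nonzero. The two line bundles are identified near $P$ and $P'$, and the
definition of $e_0$ in Lemma \ref{construct} reads
\[
e_0=\frac{\psi_0(P')\,\psi_{-1}(P)}{\psi_0(P)\,\psi_{-1}(P')}.
\]
This is continuous at $D^*$. It vanishes there, because $D^*-P'\in\Theta$. This contradicts
the hypothesis.
\endproof

\subsection{The End of the Proof}

Let $[ijk]$ be the determinant of three of the vectors $V_{j-3},\dots,V_{j+1}$, numbered
$1,\dots,5$. Equation \ref{rec} and the Pl\"ucker relation give
\[
x_j=\frac{[123][245]}{[124][235]};\qquad 1-x_j=\frac{[125][234]}{[124][235]}.
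\]
The formulas for $y_j$ are the mirror images of these, centered at $v_j$. They do not
depend on the lift. So a convex polygon has $0<x_j,y_j<1$. It follows that
\begin{equation}\label{bound}
e_0\ge\prod_{j=1}^n e_j=O_nE_n>0,
\end{equation}
and the right side is constant along the orbit.

Call a convex polygon {\it good\/} if its forward orbit stays in the open set where Lemma
\ref{linear} gives an honest conjugacy. The other polygons lie in a countable union of
proper subvarieties of $\cC_n$. For almost every $b\in B(\R)$, the following two statements
hold.
\begin{enumerate}
\item The numbers $1,\rho_1,\dots,\rho_g$ are independent over $\Q$.
\item The level set $\Lambda_b$ of $I$ in $\cC_n^+$ is empty or a smooth $g$-manifold, and the
good polygons have full measure in it.
\end{enumerate}
The first was proved in \S 5.1. The second follows from generic smoothness, because each
proper subvariety meets the general complex level set in dimension less than $g$.

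Fix such a $b$, and let $v\in\Lambda_b$ be good. Its forward $T^4$-orbit consists of convex
polygons and is dense in a real torus $\T$. By Equation \ref{bound}, Lemma \ref{torus} applies
to $\T$. So $\T$ depends only on $b$, and it contains every good polygon of $\Lambda_b$.

The forward $T^{4k}$-orbit of $v$ is dense in $\T$. Its closure therefore contains all the good
polygons of $\Lambda_b$, and hence all of $\Lambda_b$. The same is then true of the larger
$T^{2k}$-orbit. This proves the first statement of the theorem.

Finally, $T^{4k}$ is ergodic on $\T$. So a measurable $T^{2k}$-invariant function is almost
everywhere constant on almost every $\Lambda_b$. By Fubini's theorem, it agrees almost
everywhere with a function of $I$.

\section{References}

\begin{description}
\item[{[A]}] Y. Andr\'e, {\it Mumford--Tate groups of mixed Hodge structures and the theorem of
the fixed part\/}, Compositio Math. {\bf 82} (1992).
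\item[{[ACZ]}] Y. Andr\'e, P. Corvaja and U. Zannier, with an appendix by Z. Gao, {\it The Betti
map associated to a section of an abelian scheme\/}, Invent. Math. {\bf 222} (2020).
\item[{[CG]}] C. Ciliberto and G. van der Geer, {\it On the Jacobian of a hyperplane section of a
surface\/}, Lecture Notes in Math. {\bf 1515} (1992), 33--40.
\item[{[D]}] P. Deligne, {\it Th\'eorie de Hodge II\/}, Publ. Math. IH\'ES {\bf 40} (1971).
\item[{[DN]}] B. Dubrovin and S. Natanzon, {\it Real theta-function solutions of the
Kadomtsev--Petviashvili equation\/}, Math. USSR Izv. {\bf 32} (1989).
\item[{[F]}] J. Fay, {\it Theta Functions on Riemann Surfaces\/}, Lecture Notes in Math.
{\bf 352} (1973).
\item[{[GH]}] B. Gross and J. Harris, {\it Real algebraic curves\/}, Ann. Sci. \'Ecole Norm. Sup.
{\bf 14} (1981).
\item[{[GI]}] T. George and G. Inchiostro, {\it The cluster modular group of the dimer model\/},
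arXiv:1909.12896.
\item[{[MM]}] P. van Moerbeke and D. Mumford, {\it The spectrum of difference operators and
algebraic curves\/}, Acta Math. {\bf 143} (1979).
\item[{[OST1]}] V. Ovsienko, R. Schwartz and S. Tabachnikov, {\it The pentagram map: a discrete
integrable system\/}, Comm. Math. Phys. {\bf 299} (2010).
\item[{[OST2]}] V. Ovsienko, R. Schwartz and S. Tabachnikov, {\it Liouville--Arnold integrability
of the pentagram map on closed polygons\/}, Duke Math. J. {\bf 162} (2013).
\item[{[S1]}] R. Schwartz, {\it The pentagram map\/}, Experiment. Math. {\bf 1} (1992).
\item[{[S2]}] R. Schwartz, {\it Discrete monodromy, pentagrams, and the method of
condensation\/}, J. Fixed Point Theory Appl. {\bf 3} (2008); arXiv:0709.1264.
\item[{[So]}] F. Soloviev, {\it Integrability of the pentagram map\/}, Duke Math. J. {\bf 162} (2013).
\item[{[V]}] V. Vinnikov, {\it Self-adjoint determinantal representations of real plane curves\/},
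Math. Ann. {\bf 296} (1993).
\item[{[W]}] M. Weinreich, {\it The algebraic dynamics of the pentagram map\/}, Ergodic Theory
Dynam. Systems {\bf 43} (2023).
\end{description}

\end{document}
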